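# Embedded eigenvalues and singular continuous spectrum on open manifolds of positive curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove, in every dimension $n\ge3$, the conjecture that the Laplacian of a complete noncompact manifold of nonnegative sectional curvature has no $L^2$ eigenfunctions. The counterexample is an explicit real-analytic metric on $\mathbb R^n$ with positive curvature operator, a pole, and infinitely many eigenvalues. For $n\ge4$, positive curvature also allows eigenvalues that are dense in an interval, and singular continuous spectrum.

## 1. Introduction

Let $M^n$ be complete and noncompact, with nonnegative sectional curvature. The spectrum of $-\Delta$ is $[0,\infty)$; see [LZ]. Can it contain an eigenvalue? The conjecture that it cannot is associated with Escobar and Freire [E, EF]; see also Yau's problem list [Y].

### Previous results

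The following conditions are known to exclude eigenvalues. Here $r$ is the distance from a pole and $K_{\rm rad}$ is the curvature of planes containing $\nabla r$.

- Rotational symmetry (Escobar [E]).
- A pole, and $K_{\rm rad}\le c_n(1-c_n)/r^2$ with $c_n=(n-2)/n$. There is also a version for souls (Karp [K], Escobar–Freire [EF]; see also [DG]).
- A pole, and $\operatorname{Hess}r\ge \frac ar(g-dr^2)$ near infinity with $a>\frac{n-1}{n+1}$ (Kumura [Ku]).
- Euclidean volume growth and quadratic curvature decay (Donnelly [D1]).

Under the weaker assumption $\mathrm{Ric}\ge0$, Donnelly [D2] reports both positive and negative results. Without a sign condition on curvature, embedded eigenvalues occur on cylindrical ends [CZ], and dense eigenvalues and singular continuous spectrum also occur [JL]. I know of no earlier example with nonnegative sectional curvature and any singular spectrum. The older attributions above are from memory, and none of these results is used in the proofs.

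### New results

**Theorem A.** Let $n\ge3$ and $0<\varepsilon\le1/10$. On $\mathbb R^n$ put $r=|x|$ and
$$\mu=1-\varepsilon\frac{x_{n-1}^2+x_n^2}{(1+r^2)^{3/2}},\qquad
g_\varepsilon=\frac{|dx|^2+(x\cdot dx)^2}{1+r^2}-\varepsilon(1+\mu)\frac{(x_{n-1}dx_n-x_ndx_{n-1})^2}{(1+r^2)^{5/2}}.$$
This metric is complete, has a pole, and has positive curvature operator, hence positive sectional curvature. Its Laplacian has infinitely many eigenvalues accumulating at $n-1$. If $n\ge4$, eigenvalues accumulate at $\ell(\ell+n-2)$ for every $\ell\ge1$.

**Theorem B.** For every $n\ge4$ there is an interval $I\subset(0,\infty)$ of positive length such that each of the following occurs for some smooth complete metric on $\mathbb R^n$ with positive curvature operator:

1. the singular continuous spectrum of $-\Delta$ contains $I$;
2. the eigenvalues of $-\Delta$ are dense in $I$.

**Theorem C.** (a) Suppose $M^n$ has a pole and $K_{\rm rad}\ge0$. There are no eigenvalues if $n=2$, or if $n\in\{3,4\}$ and $K_{\rm rad}\le 1/(4r^2)$.

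(b) For every $n\ge3$ and $\delta>0$, there is a complete metric on $\mathbb R^n$ with a pole, positive curvature operator, $K_{\rm rad}\le(\frac14+\delta)/r^2$, and infinitely many eigenvalues.

Part (a) follows from the classical argument of [K, EF] and is included to show sharpness. For manifolds with a pole, the conjecture fails exactly when $n\ge3$. The constant $1/4$ is optimal for $n=3,4$. Surfaces without a pole are not treated here.

### Method

Jäger and Saitō [JS] exclude eigenvalues of $-\mu^{-1}\Delta$ by a radial multiplier identity. Their key observation is that the variation of the medium contributes a single term, whose sign is fixed if the medium is monotone outward.

Nonnegative curvature supplies a similar monotonicity, since spheres about a pole expand. We show that an analogous term, the first variation (1) of the quadratic form, can nevertheless have the wrong sign, and that the wrong sign creates eigenvalues. The same term yields the potential wells used for Theorem B. The classical multiplier identity (2) then rules out eigenvalues in the proof of B(1).

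We also use separation by symmetry as in [ELV], long barriers as in [SS], Simon's category theorems [S], and localization arguments modelled on [Kl, vDK].

## 2. The multiplier identity

Functions are real-valued. For a metric $g$ and $E\in\mathbb R$, put
$$B_{g,E}(u)=\int(|\nabla u|^2-Eu^2)\,dv_g,\qquad T=du\otimes du-\tfrac12(|\nabla u|^2-Eu^2)g.$$
Differentiating the inverse metric and the volume form gives
$$\frac d{ds}B_{g_s,E}(u)=-\int\langle T,\partial_sg_s\rangle\,dv_{g_s}.\tag{1}$$
If $-\Delta u=Eu$, direct differentiation gives $\operatorname{div}T=0$. Hence, for compactly supported vector fields $X$,
$$\int\langle T,\mathcal L_Xg\rangle\,dv_g=0.\tag{2}$$
On a complete manifold, an $L^2$ eigenfunction lies in $H^1$, so $T\in L^1$.

Take $g=\mu|dx|^2$ on $\mathbb R^2$ and $X=x\cdot\nabla$. The integrand in (2) is then $E(2\mu+x\cdot\nabla\mu)u^2\,dx$. For two media, $x\cdot\nabla\mu=(\mu_2-\mu_1)(x\cdot n^{(1)})\,dS$. This is exactly the quantity assumed nonnegative in [JS].

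**Proof of Theorem C(a).** Let $a_1=1,a_2,\dots,a_n$ be the eigenvalues of $\operatorname{Hess}(r^2/2)$, with $a_1$ radial. Riccati comparison gives $a_i\le1$. Also $a_i\ge0$, since a negative principal curvature would blow up at a finite radius. If $K_{\rm rad}\le1/(4r^2)$, comparison with the warping function $\sqrt r$ gives $a_i\ge1/2$.

Let $u$ be an eigenfunction. Apply (2) to $\zeta(r/R)\,r\nabla r$, with $\zeta$ a cutoff, and let $R\to\infty$. Add $cB_{g,E}(u)=0$ and put $S=\sum a_i-c$. In an orthonormal eigenframe,
$$\int\Big(\sum_i(2a_i-S)u_i^2+ESu^2\Big)=0.$$
Take $c=1$ if $n=2$, and $c=(n+1)/2$ if $n=3,4$. Then $0\le S\le3/2$ and $S\le2a_i$ for every $i$. Thus $\partial_ru=0$ and $u$ is constant. Since the volume is infinite, $u=0$. ∎

## 3. The wrong sign creates eigenvalues

**Proposition 1.** Let a compact group $\Gamma$ act isometrically on a complete manifold $M$. Suppose that outside a compact set $M=(R_0,\infty)\times\Sigma$, where $\Sigma$ is closed and $\Gamma$ acts only on $\Sigma$. Suppose also that
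$$g=dr^2+\sigma-r^{-1}h+O(r^{-2})$$
for an invariant metric $\sigma$ and an invariant symmetric tensor $h$ on $\Sigma$.

Fix an irreducible representation occurring in $L^2(\Sigma)$. Let $\Lambda$ be the lowest eigenvalue of $-\Delta_\sigma$ in its isotypic component. Let $\phi$ be a normalized eigenfunction in that component, with tensor $T$ formed from $(\sigma,\Lambda,\phi)$. If
$$\gamma:=\int_\Sigma\langle T,h\rangle\,dv_\sigma<0,$$
then the spectrum below $\Lambda$ in the corresponding component of $L^2(M)$ is an infinite sequence of eigenvalues of finite multiplicity tending to $\Lambda$.

**Proof.** Let $u$ lie in that component and be supported in $\{r>R\}$. Applying the definition of $\Lambda$ on each slice gives
$$\int|\nabla u|^2\ge(\Lambda-C/R)\int u^2.\tag{3}$$
By the decomposition principle, applied with invariant cutoffs, the component has no essential spectrum below $\Lambda$.

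Take $0\ne\chi\in C_c^\infty(1,2)$ and $u_R=\chi(r/R)\phi$. By (1),
$$B_{g,\Lambda}(u_R)=\gamma\int_1^2\chi(s)^2\frac{ds}s+O(R^{-1}).$$
This is negative for large $R$. The functions $u_{2^j}$ have disjoint supports, so the form is negative on an infinite-dimensional space. The min–max principle finishes the proof. ∎

## 4. Proofs of Theorems A and C(b)

Write $x=(x',x'')\in\mathbb R^{n-2}\times\mathbb R^2$. Let $s=|x''|/r$, and let $\theta$ be the polar angle of $x''$. The round metric on $S^{n-1}$ is $\sigma_++s^2d\theta^2$. Here $\sigma_+$ is the metric of a round $(n-2)$-dimensional hemisphere with height function $s$.

Let $f$ be smooth and odd, with $f'(0)=1$ and $f>0$ on $(0,\infty)$. Put $q=r^2(1+r^2)^{-3/2}$ and consider
$$g=dr^2+f^2\sigma_++\psi^2d\theta^2,\qquad \psi=fs\mu,\qquad \mu=1-\varepsilon qs^2.\tag{4}$$
This differs from the smooth rotationally symmetric metric with profile $f$ by
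$$-\varepsilon(1+\mu)(f/r)^2(1+r^2)^{-3/2}(x_{n-1}dx_n-x_ndx_{n-1})^2.$$
It is therefore smooth on $\mathbb R^n$. The rays from $0$ are unit-speed geodesics, so $g$ is complete and $0$ is a pole. For $f=r/\sqrt{1+r^2}$ we obtain $g_\varepsilon$.

### Curvature

On $\{s>0\}$, (4) is a warped product with circle fibre over the base $dr^2+f^2\sigma_+$. Its curvature operator is the direct sum of that of the base and $-\operatorname{Hess}\psi/\psi$. The eigenvalues for the base are among
$$K=-f''/f,\qquad K^\perp=(1-f'^2)/f^2.$$

Use an orthonormal frame of the base with $e_0=\partial_r$ and $e_1$ parallel to $\nabla s$. On the hemisphere, $\operatorname{Hess}s=-s\sigma_+$ and $|ds|^2=1-s^2$. With $b=fq$, we get
$$-\mu\frac{\operatorname{Hess}\psi}{\psi}=\operatorname{diag}(K,K^\perp,\dots,K^\perp)+\varepsilon Z,\qquad Z=\frac{\operatorname{Hess}(bs^3)}{fs}.\tag{5}$$
The nonzero entries of $Z$ are
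$$Z_{00}=\frac{s^2b''}f,\qquad Z_{01}=Z_{10}=3s\sqrt{1-s^2}\,\frac{q'}f,$$
$$Z_{11}=\frac{(6-9s^2)q+s^2f'b'}{f^2},\qquad Z_{jj}=\frac{-3s^2q+s^2f'b'}{f^2}\quad(j\ge2).$$

For Theorem A, put $\tau=(1+r^2)^{-1/2}$. Then $f^2+\tau^2=1$, $f'=\tau^3$, $\tau'=-f\tau^2$ and $q=f^2\tau$. Consequently
$$K=3\tau^4,\qquad K^\perp=1+\tau^2+\tau^4,\qquad q'/f=\tau^2(2\tau^2-f^2),$$
$$f'b'/f^2=\tau^5(3\tau^2-f^2),\qquad b''/f=6\tau^7-16f^2\tau^5+2f^4\tau^3.$$
Since $f\tau\le1/2$,
$$Z_{00}\ge-8\tau^4,\qquad |Z_{01}|\le3\tau^2,\qquad Z_{jj}\ge-4\quad(j\ge1).$$
For $\varepsilon\le1/10$, the quadratic form (5) is therefore at least
$$2.2\,\tau^4\xi_0^2-0.6\,\tau^2|\xi_0\xi_1|+0.6\sum_{j\ge1}\xi_j^2\ \ge\ 0.3\,\tau^4|\xi|^2.$$
As $0<\mu\le1$, the curvature operator is at least $0.3\,\tau^4$ on a dense set, and hence everywhere.

### Eigenvalues

Suppose $f=L+O(r^{-2})$ at infinity; in Theorem A, $L=1$. Then (4) has the form required in Proposition 1, with $\sigma$ the round metric of radius $L$ and $h=2\varepsilon L^2s^4d\theta^2$.

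Let $\Gamma=O(n-2)$ act on $x'$. Take its representation on homogeneous harmonic polynomials of degree $\ell\ge1$. This is nonzero for $\ell=1$ when $n=3$, and for all $\ell$ when $n\ge4$. It does not occur among polynomials on $\mathbb R^n$ of degree less than $\ell$. Hence $\Lambda=\ell(\ell+n-2)/L^2$, and we may take $\phi$ to be the normalized restriction of such a polynomial in $x'$.

The function $\phi$ is independent of $\theta$, and $\operatorname{tr}_\sigma h=2\varepsilon s^2$. Therefore
$$\gamma=-\varepsilon\int s^2(|\nabla\phi|^2-\Lambda\phi^2)=-\frac\varepsilon2\int\phi^2\Delta_\sigma(s^2).$$
We have $\Delta_\sigma(s^2)=(4-2ns^2)/L^2$. Gaussian integration in polar coordinates gives $\int s^2\phi^2=2/(n+2\ell)$. Thus
$$\gamma=-\frac{4\varepsilon\ell}{L^2(n+2\ell)}<0.\tag{6}$$
Proposition 1 now proves Theorem A. ∎

### The constant 1/4

Let $\kappa_1=\frac14+\frac\delta2$. For $0\le\kappa\le\kappa_1$, solve
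$$f''+Kf=0,\qquad f(0)=0,\quad f'(0)=1,\qquad K=\frac{\kappa}{(1+r^2)(1+r^2/R^2)}.$$
By Kneser's criterion, solutions of $f''+\kappa_1f/(1+r^2)=0$ oscillate. We can therefore fix $R$ so large that $\inf f'<0$ when $\kappa=\kappa_1$.

Because $\int rK\,dr<\infty$, the number $\inf f'$ depends continuously on $\kappa$. It equals $1$ at $\kappa=0$. Choose $\kappa$ for which it vanishes. Then $f>0$ and $f'$ decreases strictly to zero. From $f'=\int_r^\infty Kf$ and $f\le r$, we first obtain that $f$ is bounded. It follows that $f'=O(r^{-3})$ and $f=L+O(r^{-2})$.

Write $\langle r\rangle=\sqrt{1+r^2}$. We have $K\ge c\langle r\rangle^{-4}$ and $K^\perp\ge c$. Also $b''/f=q''+2f'q'/f-Kq$, and $q''>0$ for large $r$. Hence
$$-C\langle r\rangle^{-4}\le Z_{00}\le C\langle r\rangle^{-3},\qquad |Z_{01}|\le C\langle r\rangle^{-2},\qquad |Z_{jj}|\le C.$$
For small $\varepsilon$, (5) is positive definite, locally uniformly up to $s=0$. Moreover
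$$r^2K_{\rm rad}\le\frac{\kappa+C\varepsilon}{1-\varepsilon}\le\frac14+\delta.$$
Equation (6) supplies the eigenvalues. This proves Theorem C(b). ∎

## 5. A family of metrics for Theorem B

We use a manifold with an eigenfunction as a noncompact cross-section. Its eigenvalue can be made to oscillate along an extra direction without losing positive curvature.

From now on, **all spectra refer to functions odd under $x_1\mapsto-x_1$**. These form a reducing subspace, so it suffices to prove Theorem B there.

### The cross-section

Let $N=\mathbb R^{n-1}$, with the metric $\hat g=g_{1/10}$ of Theorem A. Put $F=\sqrt{1+r^2}$.

Distance spheres are convex, as in §2. They are strictly convex, because by the Riccati equation and positive curvature a zero principal curvature would become negative. Thus $\operatorname{Hess}_{\hat g}F>0$. Also $|dF|\le1$.

After replacing $r$ by $\sqrt2\,r$, Proposition 1 and (6) with $\ell=1$ apply to $g^N_0=\hat g+dF^2$ and the reflection group. The bottom $E_0$ of its spectrum is therefore an isolated eigenvalue, with $0<E_0<\Lambda=n-2$. It is simple, since it is the Dirichlet ground state energy on the connected set $\{x_1>0\}$.

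Let $\phi_0$ be the normalized eigenfunction and $T$ its tensor. For even $p\in C_c^\infty(N)$, put
$$g^N_s=\hat g+d(F+sp)^2.$$
By (1) and $\operatorname{div}T=0$,
$$\frac d{ds}\Big|_{s=0}B_{g^N_s,E_0}(\phi_0)=2\int p\,\langle T,\operatorname{Hess}_{g^N_0}F\rangle.\tag{7}$$
Here $\operatorname{Hess}_{g^N_0}F=\operatorname{Hess}_{\hat g}F/(1+|dF|_{\hat g}^2)>0$.

Local elliptic estimates on the end show that $\phi_0\to0$ at infinity. So $\phi_0^2$ attains a maximum, and there $T=\frac12E_0\phi_0^2g_0^N>0$. We can thus fix $p$ so that (7) equals $-1$. The lowest eigenvalue $e(s)$ of $g^N_s$ then satisfies
$$e(s)\le E_0-s+Cs^2.\tag{8}$$
By min–max, for small $s$ it is simple, equals $E_0+O(s)$, and is uniformly separated from the rest of the spectrum.

### The metrics

Choose $0\le\beta\in C_c^\infty(-\frac23,\frac23)$ with $\sum_{j\in\mathbb Z}\beta(\cdot-j)=1$. Give $\mathcal X=[0,2]^{\mathbb N}$ the product topology. For $t\in\mathcal X$, set
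$$a_t(y)=\sum_{j\ge1}t_j\beta(\log y-j)\quad(y>0),\qquad a_t(y)=0\quad(y\le0).$$
Then $|a_t^{(i)}|\le C\langle y\rangle^{-i}$ for $i=0,1,2$, and $a_t=t_j$ on $[e^{j-1/3},e^{j+1/3}]$.

Let $G'(y)=\arctan y-\pi/2$. On $M=N\times\mathbb R$ define
$$\Phi_t=F(x)+\eta\big(AG(y)+a_t(y)p(x)\big),\qquad g_t=\hat g+dy^2+d\Phi_t^2.$$
We first fix $A$ large and then take $\eta>0$ small. Constants $C,c$ are independent of $\eta$ and $t$. Constants $C_*,c_*$ may depend on them and on the solution under discussion.

The function $\Phi_t$ has positive definite Hessian for $\hat g+dy^2$. This is clear for $x\notin\operatorname{supp}p$. For $x\in\operatorname{supp}p$, the Hessian on a vector $(\xi,\zeta)$ is at least
$$(c-C\eta)|\xi|^2-2C\eta\frac{|\xi||\zeta|}{\langle y\rangle}+\eta(A-C)\frac{\zeta^2}{\langle y\rangle^2},$$
with $c,C$ independent of $A$. This is positive for $A=C+1$ and small $\eta$.

The metric $g_t$ is induced on the graph of $\Phi_t$ in $(N,\hat g)\times\mathbb R^2$. It is complete, and the Gauss equation shows that **its curvature operator is positive**.

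The metric $g_t$ is also within a factor $1+O(\eta)$ of $g_0^N+dy^2$. In particular, the proper function $w=F+|y|$ satisfies
$$|\nabla w|\le C,\qquad \operatorname{vol}\{w<R\}\le CR^2,\tag{9}$$
and all unit balls have volume at least $c$.

Let $H_t$ be $-\Delta_{g_t}$ on odd functions, and put
$$I=[E_0-\eta/2,\ E_0-\eta/4].$$

**Lemma 2.** (i) If $\limsup t_j\ge1$, then $I\subset\operatorname{spec}H_t$.

(ii) For $t=0$ there is $R_*$ such that every odd $u\in H^1$ supported in $\{w>R_*\}$ satisfies
$$\int|\nabla u|^2\ge(E_0-\eta/10)\int u^2.$$

**Proof.** (i) Along a subsequence, $t_j\to t_*\in[1,2]$. The translates of $g_t$ by $e^j$ in $y$ converge locally smoothly to $g^N_{\eta t_*}+dy^2$. This product has spectrum $[e(\eta t_*),\infty)$, which contains $I$ by (8). Transplant its compactly supported approximate eigenfunctions.

(ii) For constant $\nu$,
$$\hat g+dy^2+(dF+\nu\,dy)^2=\hat g+\frac{dF^2}{1+\nu^2}+(1+\nu^2)\Big(dy+\frac{\nu\,dF}{1+\nu^2}\Big)^2.$$
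This is a product metric with spectrum in $[E_0-C\nu^2,\infty)$. As $y\to\pm\infty$, our metric approaches such a metric uniformly, with $\nu=0$ or $\nu=-\pi A\eta$. Functions supported in $\{|y|>Y\}$ therefore have Rayleigh quotient at least $E_0-C\eta^2-o(1)$ as $Y\to\infty$.

On $\{|y|<2Y,\ w>R_*\}$ we have $F>R_*-2Y$. For $R_*$ large, (3) gives the lower bound $\Lambda-C\eta>E_0$ there.

Combine these estimates using a partition $\sum\chi_i(y)^2=1$ at scale $Y$. The error $\sum|\nabla\chi_i|^2$ is $O(Y^{-2})$. Choose $\eta$ small, then $Y$ large, then $R_*$ large. ∎

## 6. Singular continuous spectrum

**Lemma 3.** If $t_j=1$ for all large $j$, then $H_t$ has no eigenvalue in $I$.

**Proof.** Suppose $H_tu=Eu$ with $E\in I$. We take norms and integrals in the product metric $g_\infty=g^N_\eta+dy^2$, except when using (2).

We have $|g_t-g_\infty|\le C\eta$ everywhere. For large positive $y$, also $|g_t-g_\infty|\le C/y$ and $|\partial_yg_t|\le C/y^2$. The weak equation therefore reads
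$$\int(\nabla u\cdot\nabla\psi-Eu\psi)=\int(b\cdot\nabla\psi+b_0\psi).\tag{10}$$
The error $\mathcal B=|b|+|b_0|$ satisfies
$$\mathcal B\le C\eta(|\nabla u|+|u|)\ \text{ everywhere},\qquad
\mathcal B\le \frac Cy(|\nabla u|+|u|)\ \text{ for large }y.\tag{11}$$

Let $\phi$ be the normalized ground state of $g_\eta^N$. Write $u=\chi(y)\phi+v$, with $v(\cdot,y)\perp\phi$. Put $k^2=E-e(\eta)$, so that $0<k\le1$. The uniform spectral gap gives
$$D(y):=\int_N(|\nabla v|^2-Ev^2)\ge c_0\int_N(|\nabla v|^2+v^2),\tag{12}$$
where $\nabla$ includes $\partial_y$ and $c_0\in(0,1]$ is independent of $\eta$.

*Step 1: exponential decay.* Put
$$\mathcal E(y)=\int_N(|\nabla u|^2+u^2),\qquad m(Y)=\int_Y^\infty\mathcal E.$$
Apply (2) for $g_t$ to $X=\xi(y)\partial_y$, with $\xi\in C_c^\infty(\mathbb R)$. A cutoff in $N$ can be removed because $T\in L^1$. Writing $dv_{g_t}=\rho\,dv_{g_\infty}$, we find that the flux
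$$J(y)=2\int_NT(\nabla^{g_t}y,\partial_y)\rho$$
satisfies $J'=\int_N\langle T,\partial_yg_t\rangle_{g_t}\rho$. Thus $|J'|\le Cy^{-2}\mathcal E$ for large $y$. Since $J$ is integrable, it follows that
$$\int_Y^\infty|J|\le Cm(Y)/Y.$$

On the other hand,
$$J=\chi'^2+k^2\chi^2+2\int_Nv_y^2-D+O(\mathcal E/y).$$
By (12), $J+2D\ge c_*\mathcal E$ for large $y$.

Test (10) with $\zeta(y)v$, where $\zeta$ increases from $0$ to $1$ on $[Y-1,Y]$. This gives
$$\int_Y^\infty D\le C\big(m(Y-1)-m(Y)\big)+Cm(Y-1)/Y.$$
Combining these estimates yields $(c_*+C)m(Y)\le C(1+1/Y)m(Y-1)$. Hence $m$ decays exponentially.

*Step 2: vanishing.* Put $\delta=c_0/2$. Choose $\alpha\in(0,\delta]$ so that $e^{\alpha y}(|u|+|\nabla u|)\in L^2(y>0)$. Define
$$\vartheta(y)=\begin{cases}\delta y,&y\le Y,\\ \delta Y+\alpha(y-Y),&y\ge Y.\end{cases}$$
Write $\|z\|_\vartheta=\|e^\vartheta z\|_2$ and $\|z\|_{1,\vartheta}^2=\|z\|_\vartheta^2+\|\nabla z\|_\vartheta^2$. Then $\|u\|_{1,\vartheta}<\infty$.

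Test (10) with $e^{2\vartheta}v$; cutoffs in $y$ justify this. Using (12) and $|2\vartheta'vv_y|\le\delta(v^2+v_y^2)$, we get
$$\|v\|_{1,\vartheta}\le C\|\mathcal B\|_\vartheta.$$

Testing with functions of $y$ times $\phi$ gives the system
$$\chi'=z+f_1,\qquad z'=-k^2\chi-f_0,\qquad |f_0|+|f_1|\le C\|\mathcal B(\cdot,y)\|_{L^2(N)}.$$
Its propagator over a distance $d$ has norm at most $C(1+d)$, uniformly for $0<k\le1$. By Step 1 we may integrate from $+\infty$:
$$|\chi(y)|+|z(y)|\le C\int_y^\infty(1+y'-y)\,\|\mathcal B(\cdot,y')\|_{L^2(N)}\,dy'.$$
For $y<y'$, the factor $e^{\vartheta(y)-\vartheta(y')}$ is at most $e^{-\alpha(y'-y)}$. It equals $e^{-\delta(y'-y)}$ when $y'\le Y$. Young's inequality and (11) now give
$$\|u\|_{1,\vartheta}\le C\|\mathcal B\|_\vartheta+C_*\|1_{y>Y}\mathcal B\|_\vartheta\le(C\eta+C_*/Y)\|u\|_{1,\vartheta}.$$
Here $C$ is independent of $\alpha$, and $C_*$ is independent of $Y$. With $\eta$ fixed so that $C\eta<1/2$, taking $Y$ large proves $u=0$. ∎

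**Proof of Theorem B(1).** We use Simon's results [S, Theorems 1.1–1.3]. Consider a family of self-adjoint operators on a separable Hilbert space, parametrized by a complete metric space and continuous in the strong resolvent sense. Each of the following conditions defines a $G_\delta$ set of parameters:

- there is no eigenvalue in a given closed set;
- there is no absolutely continuous spectrum in a given open set;
- the spectrum contains a given closed set.

Transfer the operators $H_t$ to one Hilbert space by multiplying by the square root of the volume density. Odd $C_c^\infty$ functions form a common core, on which $H_t$ depends continuously on $t\in\mathcal X$. This gives strong resolvent continuity.

Sequences eventually equal to $1$ are dense in $\mathcal X$. By Lemmas 2(i) and 3, their spectra contain $I$ and they have no eigenvalue in $I$.

Sequences eventually equal to $0$ are also dense. Their metrics agree with the metric for $t=0$ outside a compact set. By Lemma 2(ii), they have no essential spectrum in $I$, hence no absolutely continuous spectrum there.

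By Baire's theorem, for a dense $G_\delta$ set of $t$, the spectrum of $H_t$ contains $I$ and is purely singular continuous there. ∎

## 7. Dense point spectrum

Let the numbers $t_{3k}$ be independent and uniformly distributed on $[1,2]$, and set all other $t_j=0$. By Lemma 2(i), $I\subset\operatorname{spec}H_t$. We prove that the spectrum in $I$ is almost surely pure point. This implies Theorem B(2).

Put $R_k=e^{3k}$. For large $k$, the perturbation depending on $t_{3k}$ is supported in $\{R_k/2<w<3R_k\}$. Since $e^3>20$, the metric on the barrier $\{3R_k\le w\le10R_k\}$ is that for $t=0$.

Let $D_k$ and $A_k$ be the odd Dirichlet Laplacians on
$$\{w<7R_k\}\qquad\text{and}\qquad\{4R_{k-1}<w<7R_k\},$$
respectively. For large $k$, the operator $A_k$ depends only on $t_{3k}$, and $D_{k-1}$ does not depend on it.

For $\mathrm{Ric}\ge0$, the heat kernel satisfies $p_1(z,z)\le C_n/\operatorname{vol}B(z,1)$ by [LY]. Together with (9) and domain monotonicity, this has two consequences:

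- each of $D_k$ and $A_k$ has at most $CR_k^2$ eigenvalues below $E_0$;
- the operator $w^{-2}e^{-H_t/2}$ is Hilbert–Schmidt.

### Step 1: separation of eigenvalues

Put $s=\eta t_{3k}$ and $E_*=E_0-\eta/5$. Let $u$ be a normalized eigenfunction of $A_k$ with eigenvalue $E<E_*$. Keep $u$ and $E$ fixed, and let $B(s')$ be the value of the form $B_{g,E}(u)$ at parameter $s'$.

Then $B(s)=0$ and $|B''|\le C$. For large $k$, Lemma 2(ii) gives $B(0)\ge\eta/10-C\eta^2$. By Taylor's formula,
$$-sB'(s)\ge\eta/10-C\eta^2\ge\eta/20.$$
So $B'(s)\le-1/40$: the term (1) has a definite sign.

By analytic perturbation theory, each ordered eigenvalue of $A_k$ is continuous and piecewise analytic in $s$. Its derivative is $B'(s)$ for a corresponding normalized eigenfunction. While below $E_*$, it therefore decreases at speed at least $1/40$.

Condition on $D_{k-1}$. The probability that $D_{k-1}$ and $A_k$ have eigenvalues below $E_*$ within $R_k^{-5}$ of each other is at most $C\eta^{-1}R_k^4R_k^{-5}$. This is summable. By Borel–Cantelli, almost surely there is no such pair for any large $k$. Fix such a $t$.

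### Step 2: polynomially bounded solutions lie in $L^2$

Suppose $E\in I$ and $u\ne0$ is odd, with $-\Delta u=Eu$ and $w^{-2}u\in L^2$. For compactly supported Lipschitz $\zeta$,
$$B_{g_t,E}(\zeta u)=\int|\nabla\zeta|^2u^2.$$
Take $\zeta=e^{\alpha d}-1$, where $d=\operatorname{dist}(w,\mathbb R\setminus[3R_k,10R_k])$. By Lemma 2(ii), the left side is at least $\frac{3\eta}{20}\|\zeta u\|^2$. On the barrier, $|\nabla\zeta|^2\le C\alpha^2(\zeta^2+1)$.

For small $\alpha>0$ we obtain $\|\zeta u\|\le C_*R_k^2$. Caccioppoli's inequality then gives
$$\|u\|_{H^1(5R_k<w<6R_k)}\le C_*e^{-c_*R_k}.\tag{13}$$

Let $\chi_k$ be a Lipschitz function of $w$ that equals $1$ for $w\le5R_k$, equals $0$ for $w\ge6R_k$, and is linear in between. For either Dirichlet operator $L$, the spectral theorem gives
$$\min\{1,\operatorname{dist}(E,\operatorname{spec}L)\}\,\|v\|_2\le C\|(L-E)v\|_{H^{-1}}\qquad(v\in H_0^1\text{ odd}).\tag{14}$$
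If $v=\chi u$, with $\chi$ one of these cutoffs or a difference of two, the right side is at most $C\|u\|_{H^1(\operatorname{supp}\nabla\chi)}$.

Apply (14) to $D_{k-1}$ and $\chi_{k-1}u$. The norm of $\chi_{k-1}u$ is bounded below for large $k$, so (13) yields
$$\operatorname{dist}(E,\operatorname{spec}D_{k-1})\le C_*e^{-c_*R_k}.$$
Step 1 now implies $\operatorname{dist}(E,\operatorname{spec}A_k)\ge\frac12R_k^{-5}$ for large $k$. Applying (14) to $A_k$, we get
$$\|(\chi_k-\chi_{k-1})u\|_2\le C_*R_k^5e^{-c_*R_k}.$$
These bounds are summable. Thus $u\in L^2$, and $E$ is an eigenvalue.

### Step 3: the spectral measure

We finish with the standard generalized eigenfunction argument of Berezanskii. Let $P$ be the spectral resolution of $H_t$. Fix an odd $f\in C_c^\infty$ and put $\rho_f(S)=\|P(S)f\|^2$.

The $L^2$-valued measure $S\mapsto w^{-2}P(S)f$ is absolutely continuous with respect to $\rho_f$. By Cauchy–Schwarz, its variation on $I$ is at most $\|w^{-2}P(I)\|_{\rm HS}\|f\|<\infty$. It therefore has a Radon–Nikodym density, which we write as $w^{-2}u_E$.

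Testing against a countable dense set of test functions shows that, for $\rho_f$-almost every $E\in I$,
$$-\Delta u_E=Eu_E,\qquad \langle u_E,f\rangle=1.$$
By Step 2, every such $E$ is an eigenvalue. Hence $\rho_f|_I$ is carried by a countable set. Such $f$ are dense among odd functions, so $H_t$ has pure point spectrum in $I$. This proves Theorem B(2). ∎
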